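\documentclass[12pt]{amsart}

\usepackage{amssymb,bm}
\usepackage{enumerate}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\hdim}{dim_H}
\DeclareMathOperator{\xct}{Exact}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Exact approximation order on curves]{Sets of Exact Approximation Order on Curves and Independence of Lagrange Constants}
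\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let each of $K_1,K_2,\dotsc$ be $\Q$ or an imaginary quadratic field, and let $f_i$ be a $C^1$ immersion of a fixed interval into the completion of~$K_i$. Suppose that every rational M\"obius relation among the $f_i$ and their conjugates holds at only countably many points. We prove that, for arbitrary sufficiently small $\tau_i>0$, there is a set of $x$ of Hausdorff dimension close to~$1$ on which every $f_i(x)$ is approximable by~$K_i$ to the exact order $\tau_i|q|^{-2}$. In particular, the Lagrange spectrum of any analytic arc in~$\C$ not lying on a rational circle contains a half-line, and sufficiently large Lagrange constants can be prescribed independently for all the powers of one real number. The main tool is a rigidity theorem for unipotent orbits that are required to stay away from the cusps.
\end{abstract}

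\maketitle

\section{Introduction}\label{sc:intro}

\subsection{Background}

A basic question in Diophantine approximation is how precisely the quality of the rational approximations to a number can be prescribed. Let $K$ be $\Q$ or an imaginary quadratic field, with ring of integers~$\cO$ and completion $K_\infty=\R$ or~$\C$. For $\psi\colon(0,\infty)\to(0,\infty)$, put
\[ W_K(\psi):=\bigl\{z\in K_\infty\colon |z-p/q|<\psi(|q|)\text{ for infinitely many }(p,q)\in\cO^2,\ q\ne0\bigr\} \]
and
\[ \xct_K(\psi):=W_K(\psi)\setminus\bigcup_{0<c<1}W_K(c\psi). \]

For non-increasing $\psi$ with $\psi(r)=o(r^{-2})$, these sets are well understood. In answer to a question of Beresnevich, Dickinson and Velani~\cite{BDV}, their Hausdorff dimension was found by Bugeaud~\cite{Bu1,Bu2} and Bugeaud and Moreira~\cite{BM} for $K=\Q$. He and Xiong~\cite{HX} settled the case of the Gaussian field. For vectors and matrices, see~\cite{BdS,HLW}.

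The case $r^2\psi(r)\to\tau>0$ is more delicate. Every $z\in\xct_K(\psi)$ is then badly approximable, and its \emph{Lagrange constant}
\[ L_K(z):=\limsup_{|q|\to\infty}\ \max_{p\in\cO}\frac1{|q|\,|qz-p|} \]
equals $1/\tau$. Hall~\cite{Ha} showed that $L_\Q$ takes all large values, and Parkkonen and Paulin~\cite{PP} did the same for imaginary quadratic fields. Moreira~\cite{Mo} in the real case, and He and Xiong~\cite{HX} in the Gaussian case, proved that $\xct_K(r\mapsto\tau r^{-2})$ has nearly full dimension for small~$\tau$. Recent work on Lagrange spectra in higher dimensions includes~\cite{CWZ,Kl}.

These results concern a single point which is free to move in an open set. For the weaker property of being badly approximable, one can do much more. Davenport~\cite{Da} proved that finitely many $C^1$ functions with non-vanishing derivatives, such as $x$ and~$x^2$, can be made badly approximable at the same point. Schmidt~\cite{Sc} extended this to countably many functions and obtained full dimension. Similar statements hold for curves in~$\C$, see~\cite{EGL,Mc}.

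It is natural to ask whether the exact orders can be prescribed in these situations. There are two arithmetic obstructions. First, if two numbers are related by a fixed rational M\"obius map, the ratio of their Lagrange constants is bounded; Tseng~\cite{Ts} studies the case of rational translations. Second, there are circles, such as $|z|^2=3$ for the Gaussian field, on which $L_K$ is bounded, see~\cite{BG,Hi}. We show that rational relations of these two kinds are the only source of obstructions.

\subsection{Results}

Let $\cI$ be $\{1,\dots,k\}$ or $\{1,2,\dotsc\}$. For $i\in\cI$, let $K_i$ be $\Q$ or an imaginary quadratic field, with ring of integers~$\cO_i$ and completion~$R_i$. The fields need not be distinct.

\begin{defn}\label{d:ind}
A \emph{rational relation} is an equation
\begin{equation}\label{eq:rel}
(z_i,1)\,B\begin{pmatrix}\sigma(z_j)\\1\end{pmatrix}=0,
\end{equation}
where $K_i=K_j$, $B$ is a nonsingular $2\times2$ matrix over~$\cO_i$, $\sigma$ is a continuous automorphism of~$R_i$, and $\sigma$ is not the identity if $i=j$.

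Let $f_i$, $i\in\cI$, be $C^1$ maps from one open interval to~$R_i$, with nowhere vanishing derivatives. They are \emph{independent} if each rational relation is satisfied by $(f_i(x))_{i\in\cI}$ for at most countably many~$x$.
\end{defn}

For $i\ne j$, \eqref{eq:rel} says that $z_i$ is the image of $z_j$ or~$\bar z_j$ under an element of $\PGL_2(K_i)$. For $i=j$, its solutions form at most one point or lie on a \emph{rational circle}, that is, a circle or line defined by a Hermitian form over~$K_i$. To see this, multiply by $1$ or by a purely imaginary element of~$\cO_i$ and take the real part.

\begin{thm}\label{t:main}
Let $0<\theta<1$. There are constants $\epsilon_i>0$, with $\epsilon_i$ depending only on $\theta$, $i$ and~$K_i$, such that the following holds. If the maps $f_i$ are independent and
\[ \lim_{r\to+\infty}r^2\psi_i(r)=\tau_i\in(0,\epsilon_i]\quad\text{for all $i\in\cI$}, \]
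then
\[ \hdim\bigl\{x\colon f_i(x)\in\xct_{K_i}(\psi_i)\text{ for all }i\in\cI\bigr\}\ge1-\theta. \]
\end{thm}

Note that the thresholds $\epsilon_i$ do not depend on the maps. When all $K_i=\Q$ and the maps are analytic, the first obstruction above shows that independence is also necessary. The case of one complex map gives a Hall ray on curves.

\begin{thm}\label{t:curve}
Let $K$ be imaginary quadratic and $0<\theta<1$. There is $\tau_0>0$ such that, for every $C^1$ arc $\mathcal C\subset\C$ meeting each rational circle in an at most countable set,
\[ \hdim\bigl(\mathcal C\cap\xct_K(r\mapsto\tau r^{-2})\bigr)\ge1-\theta\quad\text{for all }0<\tau\le\tau_0. \]
In particular, $L_K$ takes every value in $[1/\tau_0,\infty)$ on every analytic arc which is not contained in a rational circle.
\end{thm}

We also record two consequences with infinitely many conditions.

\begin{thm}\label{t:many}
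Let $0<\theta<1$.
\begin{enumerate}[\upshape(a)]
\item There are constants $c_1,c_2,\dotsc$ such that, for any real numbers $t_n\ge c_n$,
\[ \hdim\{x\in\R\colon L_\Q(x^n)=t_n\text{ for all }n\ge1\}\ge1-\theta. \]
\item There are constants $c_K$, one for each imaginary quadratic field, such that, for any real numbers $t_K\ge c_K$,
\[ \hdim\{z\in\C\colon L_K(z)=t_K\text{ for all }K\}\ge2-\theta. \]
\end{enumerate}
\end{thm}

We do not compute the thresholds or the exact dimensions. We also assume that $r^2\psi_i(r)$ converges, whereas \cite{HX} needs only an upper limit in the case of one free complex number.

The usual constructions insert chosen blocks into a continued fraction. They do not apply here, since fixing a long block for~$f_1(x)$ leaves no control over the corresponding block for~$f_2(x)$, and on a curve in~$\C$ most blocks are not available at a given position. Schmidt games do not apply either, since the level sets of $L_K$ are disjoint. Finally, equidistribution theorems such as those of~\cite{LMY,Sh} describe typical orbits, while the bounded orbits that we need form a null set.

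Our substitute is Theorem~\ref{t:target}. It says that any target can be reached along an orbit that remains in a \emph{fixed} compact set, unless the starting point satisfies one of finitely many rational relations, up to equivalence. The form of this statement is modelled on work of Dani and Margulis~\cite{DM}. The proof uses Margulis's polynomial divergence argument~\cite{Ma} along thick sets of return times, an idea of McMullen, Mohammadi and Oh~\cite{MMO}. As in Lee and Oh~\cite{LO}, the induction has to avoid intermediate closed orbits. For this we use height functions of the kind found in~\cite{EMM,MO}. No theorem on unipotent flows is assumed.

\subsection{Notation}
The following conventions are used throughout.
\begin{itemize}
\item The number $\theta$ and the fields $K_i$ are fixed;
\item the subscripts $i,j,\iota$ refer to components in a product, and $l,m,n$ to terms of a sequence;
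\item $\|\cdot\|$ is the maximum norm of a vector or of the coefficients of a polynomial, and also the corresponding operator norm of a matrix;
\item $\mathcal H^s$ is the $s$-dimensional Hausdorff measure.
\end{itemize}

\section{Lattices and paths}\label{sc:lat}

\subsection{Basic properties of the space of lattices}

For a finite set $\cJ\subset\cI$, put
\[ R=\prod_{i\in\cJ}R_i,\quad G=\prod_{i\in\cJ}\PGL_2(R_i),\quad \Gamma=\prod_{i\in\cJ}\PGL_2(\cO_i),\quad X=G/\Gamma=\prod_{i\in\cJ}X_i. \]
We regard $R$ as a real algebra with the norm $|z|=\max_i|z_i|$, containing $\R$ diagonally. The group $G$ acts by M\"obius maps in each coordinate. For $z,c\in R$, $\lambda\in R^\times$ and $t\in\R$, define
\[ u_z(w)=w-z,\qquad u^-_c(w)=\frac w{1+cw},\qquad a_\lambda(w)=\lambda w,\qquad g_t(w)=e^tw. \]
Then $g_tu_zg_{-t}=u_{e^tz}$ and $g_tu_c^-g_{-t}=u^-_{e^{-t}c}$. Every $h\in G$ with $h(0)$ finite has the form
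\begin{equation}\label{eq:cell}
h=u_{-b}a_\lambda u_c^-,\quad\text{that is,}\quad h(w)=b+\frac{\lambda w}{1+cw},
\end{equation}
and then
\begin{equation}\label{eq:shift}
h(v+w)=h(v)+\frac\lambda{(1+cv)^2}\cdot\frac w{1+c'w},\qquad c'=\frac c{1+cv}.
\end{equation}

We represent each component of $g\in G$ by a matrix whose determinant has modulus~$1$, and write $\|g\|=\max_i\|g_i\|$. The matrix is unique up to a scalar of modulus~$1$, which will never matter. For $y=g\Gamma$, let
\[ \delta_i(y)=\min\bigl\{\|g_i\bm v\|\colon0\ne\bm v\in\cO_i^2\bigr\},\qquad \Delta_i(y)=\inf_{t\ge0}\delta_i(g_{-t}y). \]
These depend only on~$y_i$, and we drop the subscript on a single factor. By Mahler's criterion, $\{\delta\ge\epsilon\}$ is compact in~$X_i$ for every $\epsilon>0$. Also,
\begin{equation}\label{eq:lip}
\delta_i(u_zy)\ge\delta_i(y)/(1+|z|),\qquad \delta_i(g_ty)\ge e^{-|t|/2}\delta_i(y).
\end{equation}

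\subsection{Two height functions}

The first function measures closeness to the cusps. For weights $\bm w=(w_i)$ with $w_i\ge0$ and $\sum w_i\le1$, put
\[ F_{\bm w}(y)=\sum_{i\in\cJ}w_i\,\delta_i(y)^{-1/2}. \]
We write $F$ when $w_i=2^{-i}$.

The second measures closeness to a rational relation. Let $\cB_D$ be the set of relations~\eqref{eq:rel} with $i,j\in\cJ$ and $|\det B|\le D$. We denote a relation by its matrix. For $g\in G$, put
\[ B^g=(g_i^{-1})^\top B\,\sigma(g_j^{-1}),\qquad P_{B,g}(s)=(s,1)\,B^g\begin{pmatrix}s\\1\end{pmatrix}. \]
For $\cB\subset\cB_D$, define
\[ \Phi_\cB(g)=\sum_{B\in\cB}\max\bigl(\|P_{B,g}\|^{-1/3}-1,0\bigr)\in[0,\infty]. \]

The polynomial $P_{B,g}$ gives the diagonal entries of $B^g$ and the sum of the other two. Since $|\det B^g|\le D$, a bound on $\|P_{B,g}\|$ therefore bounds~$B^g$. Moreover, replacing $g$ by $g\gamma$ with $\gamma\in\Gamma$ permutes~$\cB_D$. This proves the following fact.
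\begin{equation}\label{eq:finite}
\parbox{0.85\textwidth}{For $g\Gamma$ in a compact set and $M>0$, the number of $B\in\cB_D$ with $\|P_{B,g}\|\le M$ is bounded, and so are the corresponding matrices~$B^g$.}
\end{equation}
Hence $\Phi_D:=\Phi_{\cB_D}$ is a continuous function from $X$ to $[0,\infty]$. It is infinite exactly on the closed set
\[ \Sigma_D=\{g\Gamma\colon P_{B,g}=0\text{ for some }B\in\cB_D\}. \]

\begin{lem}\label{l:contr}
There are $T\ge3$ and $A\ge1$, depending only on~$\theta$, with $e^{\theta T}\ge1800$, and there are constants $A_D\ge1$, which may depend also on $D$ and~$\cJ$, such that each of the following inequalities holds for all $s\in[0,1]$ outside a set of measure at most~$1/10$.
\begin{enumerate}[\upshape(a)]
\item \label{le:F} $F_{\bm w}(g_Tu_sy)\le(F_{\bm w}(y)+A)/10$, for any given $y$ and~$\bm w$.
\item \label{le:Phi} $\Phi_\cB(g_Tu_sg)\le(\Phi_\cB(g)+A_D)/10$, for any given $\cB\subset\cB_D$ and $g$ with $F(g\Gamma)\le2A$.
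\end{enumerate}
\end{lem}
\begin{proof}
We use the elementary bound $\int_0^1|P(s)|^{-1/(d+1)}\,ds\le C\|P\|^{-1/(d+1)}$ for complex polynomials of degree at most $d\in\{1,2\}$, where $C$ is absolute. Choose $T\ge3$ with $Ce^{-T/4}\le1/100$ and $e^{\theta T}\ge1800$.

(a) Let $\bm v=(v',v'')$ be a shortest nonzero vector of the lattice~$y_i$. Then $\|g_Tu_s\bm v\|\ge e^{T/2}|v'-sv''|$, and the same bound holds for the nonzero lattice vectors proportional to~$\bm v$. Any other nonzero lattice vector has norm at least~$1/2$, because its determinant with $\bm v$ has modulus at least~$1$. Its image has norm at least $e^{-T/2}/4$. Thus
\[ \int_0^1F_{\bm w}(g_Tu_sy)\,ds\le Ce^{-T/4}F_{\bm w}(y)+2e^{T/4}. \]
Take $A=200e^{T/4}$ and apply Markov's inequality.

(b) We have $P_{B,g_Tu_sg}(x)=e^TP_{B,g}(s+e^{-T}x)$. So only relations with $\|P_{B,g}\|\le4e^T$ contribute to $\Phi_\cB(g_Tu_sg)$, and their number is bounded by~\eqref{eq:finite}. Since $\|P_{B,g_Tu_sg}\|\ge e^T|P_{B,g}(s)|$, each of them contributes at most $Ce^{-T/3}\|P_{B,g}\|^{-1/3}$ to the integral over~$s$. The integral is therefore at most $(\Phi_\cB(g)+A_D)/100$ for a suitable~$A_D$. Apply Markov's inequality again.
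\end{proof}

\subsection{Paths and targets}

From now on, a \emph{subspace} is a real linear subspace $V\subset R$ \emph{containing~$1$}. A \emph{$V$-path} is a sequence in $X$ with $y_{m+1}=g_Tu_{v_m}y_m$, where $v_m\in V$ and $|v_m|\le2$. For such a path,
\begin{equation}\label{eq:path}
y_m=g_{mT}u_vy_0,\qquad v=\sum_{0\le l<m}e^{-lT}v_l\in V,\quad|v|\le3.
\end{equation}
Let $\Omega=\{F\le A\}$, a compact set. For compact $Q\subset\Omega$, let $Q_V$ be the set of last terms~$y_0$ of $V$-paths $(y_m)_{m\le0}$ contained in~$Q$. By a diagonal argument, $\{(y,V)\colon y\in Q_V\}$ is compact. For the same reason, if a $V$-path $(y_m)_{m\ge0}$ eventually stays in~$Q$, then its limit points belong to~$Q_V$.

\begin{lem}\label{l:branch}
Let $Q=\Omega\cap\{\Phi_D\le A_D\}$. There is $\rho\in(0,1)$ such that, for $y\in Q$ and $z\in R$ with $|z|\le\rho$, there is a set $C(y,z)$ of sums $s=\sum_{l\ge0}e^{-lT}s_l$, $s_l\in[0,1]$, with the following properties.
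\begin{enumerate}[\upshape(a)]
\item For $s\in C(y,z)$ and $m\ge1$, we have $g_{mT}u_{z+s^{(m)}}y\in Q$, where $s^{(m)}=\sum_{l<m}e^{-lT}s_l$.
\item \label{le:sep} For each $m\ge1$, the set $C(y,z)$ contains $2^m$ points which are $e^{-mT}$-separated.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\rho$ so that $F\le2A$ and $\Phi_D\le2A_D$ on $u_zQ$ for $|z|\le\rho$. By Lemma~\ref{l:contr}, any point satisfying these two bounds is sent into~$Q$ by $g_Tu_s$ for two values $s\in[0,1]$ at least $1/2$ apart. Start from $u_zy$ and iterate. Two sums which first differ in the digit~$s_l$ are at least $e^{-lT}/4$ apart.
\end{proof}

\begin{defn}\label{d:target}
A \emph{target} in the factor $\iota\in\cJ$ is a pair $(U,S)$, where $S\ge0$ and $U\subset X_\iota$ is an open set which is invariant under all $a_\lambda$ with $|\lambda|=1$ and contains a point $y^*$ with $\Delta(y^*)\ge1/4$. Given constants $\kappa_i>0$, we associate with it the set
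\[ \cT=\bigl\{y\in X\colon g_{-S}y_\iota\in U,\ \Delta_\iota(g_{-S}y)>\kappa_\iota,\ \Delta_i(y)>\kappa_i\text{ for }i\ne\iota\bigr\}. \]
\end{defn}

Thus the whole past of a point of $\cT$ stays in a fixed compact set, except in the factor~$\iota$ during the last $S$ units of time. There it is prescribed by~$U$, as precisely as we wish.

\begin{thm}\label{t:target}
There are constants $\kappa_i\in(0,1/5)$, with $\kappa_i$ depending only on $\theta$, $i$ and~$K_i$, such that the following holds. For every finite $\cJ$ and every target, there is $D$ such that, for every subspace $V$ and every $y\in\Omega_V\setminus\Sigma_D$,
\[ g_tu_vy\in\cT\quad\text{for some $t\in\R$ and $v\in V$}. \]
\end{thm}

The essential point is that the $\kappa_i$ do not depend on the target. Only the case $V=\R$ is used in Section~\ref{sc:main}.

\section{Proof of Theorem~\ref{t:target}}\label{sc:target}

\subsection{Sketch of the proof}

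Call $(y,V)$ \emph{blocked} if $g_tu_vy\notin\cT$ for all $t\in\R$ and $v\in V$. We use induction on the number of factors and, for fixed~$\cJ$, downward induction on $\dim V$. The exceptional set found at the earlier stages is avoided by means of~$\Phi_D$.

The main step is Lemma~\ref{l:parallel}: two nearby parallel translates of $V$ cannot both be blocked. Otherwise polynomial divergence gives a whole curve of blocked translates, and magnifying this curve gives a blocked subspace of larger dimension. It follows that the blocked pairs lie on isolated sheets. Recurrence then gives each sheet a large stabilizer in~$\Gamma$, which forces a rational relation.

\subsection{Blocked pairs}

Call $y$ \emph{tame} if, for every $t\ge0$, we have $g_{-t}y\in h\Omega$ for some $h$ with $\|h\|\le1000e^T$. We take $\kappa_i$ so small that $\Delta_i\ge2\kappa_i$ at all tame points. Since $\delta_i\ge(2^iA)^{-2}$ on~$\Omega$, this condition involves only $\theta$ and~$i$. One more condition on $\kappa_i$ is imposed in Lemma~\ref{l:top}.

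By~\eqref{eq:path}, if $y\in\Omega_V$ and $t\ge0$, then $g_{-t}y\in g_ru_v\Omega$ with $0\le r\le T$ and $|v|\le3$. So $y$ is tame, with room for a further factor of norm~$100$. In particular, $u_zy$ is tame for $|z|\le10$. If a path in $\Omega$ issues from such a point, as in Lemma~\ref{l:branch}, then its terms are tame as well.

\begin{lem}\label{l:open}
Let $y_n\to y$ with $y_n$ tame, and let $z_n\to z$ in~$R$. If $g_tu_zy\in\cT$, then $g_tu_{z_n}y_n\in\cT$ for large~$n$. Consequently, if the pairs $(y_n,V_n)$ are blocked and $V_n\to V$, then $(y,V)$ is blocked.
\end{lem}
\begin{proof}
By~\eqref{eq:lip}, there is $r_0$ such that $\delta_i(g_{-r}u_{z_n}y_n)\ge3\kappa_i/2$ for all $r\ge r_0$, $i$ and~$n$. The remaining conditions in the definition of $\cT$ involve a compact range of times, and so are open.
\end{proof}

\begin{lem}\label{l:top}
If $\cJ=\{\iota\}$ and $\kappa_\iota$ is small enough in terms of $\theta$, $\iota$ and~$K_\iota$, then no pair $(y,R)$ with $y\in\Omega_R$ is blocked.
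\end{lem}
\begin{proof}
Given $y\in\Omega$ and $y'$ with $\delta(y')\ge1/4$, we can write $y=hy'$ with $h(0)$ finite, because all $\Gamma$-orbits on the projective line are infinite. Write $h$ as in~\eqref{eq:cell}. By compactness, $h$ can be chosen with $|b|,|c|,|\lambda|^{\pm1}\le M$, where $M$ depends only on $\theta$, $\iota$ and~$K_\iota$.

Apply this with $y'=g_{-m}y^*$. Then
\[ y'':=g_ma_\lambda^{-1}u_by=u^-_{e^{-m}c}\,y^* \]
lies in $U$ for large~$m$. The point $g_{-r}y''$ equals $u^-_{e^{r-m}c}\,g_{-r}y^*$, and also $a_\lambda^{-1}u_{e^{m-r}b}\,g_{m-r}y$. We use the first expression for $0\le r\le m$ and the second for $r\ge m$. They give a lower bound for $\Delta(y'')$ which does not depend on the target. If $\kappa_\iota$ is below this bound, then $g_Sy''\in\cT$. Since $\cT$ is invariant under $a_{\lambda/|\lambda|}$, the pair $(y,R)$ is not blocked.
\end{proof}

Call $V$ \emph{split} if $\mathbf eV\subset V$ for some idempotent $\mathbf e\ne0,1$ of~$R$.

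\begin{lem}\label{l:split}
Suppose that Theorem~\ref{t:target} holds for all proper subsets of $\cJ$ containing~$\iota$. Then it holds for $\cJ$ and all split subspaces.
\end{lem}
\begin{proof}
Let $D$ be the largest of the constants for the proper subsets, and let $y\in\Omega_V\setminus\Sigma_D$. Replacing $\mathbf e$ by $1-\mathbf e$ if necessary, assume that $\mathbf e_\iota=1$. Apply the theorem to the subspace $\mathbf eV$ and the projection of $y$ to the factors with $\mathbf e_i=1$. We get $t$ and $v\in\mathbf eV$ such that $g_tu_vy$ satisfies the conditions defining $\cT$ in these factors.

By Lemma~\ref{l:contr}\,\eqref{le:F}, there is an infinite $\R$-path in $\Omega$ starting at~$y$. So $g_tu_sy$ is tame for some real~$s$. Then $v'=v+s(1-\mathbf e)$ lies in~$V$, and $g_tu_{v'}y\in\cT$.
\end{proof}

\begin{lem}\label{l:field}
Suppose that $V$ is not split, and let $L_V=\{\lambda\in R\colon\lambda V\subset V\}$.
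\begin{enumerate}[\upshape(a)]
\item \label{le:field} Either $L_V=\R$, or all $R_i=\C$ and $L_V=\{(\sigma_i(w))_i\colon w\in\C\}$, where each $\sigma_i$ is the identity or complex conjugation.
\item \label{le:rot} If $(y,V)$ is blocked and $0\ne\lambda\in L_V$, then $(a_\lambda y,V)$ is blocked.
\item \label{le:V=L} If $c\ne0$ and $u_c^-(v)\in V$ for all small $v\in V$, then $c\in V=L_V$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The subalgebra $L_V$ has no nonzero nilpotents, so it is a product of fields. It has no idempotents other than $0$ and~$1$, so it is a field. Each coordinate embeds it in~$R_i$.

(b) By (a), all coordinates of $\lambda$ have modulus~$|\lambda|$. So $a_{\lambda/|\lambda|}$ preserves~$\cT$, and $g_tu_va_\lambda=a_{\lambda/|\lambda|}\,g_{t+\log|\lambda|}\,u_{v/\lambda}$.

(c) The quadratic term of $v/(1+cv)$ gives $cv^2\in V$. By polarization, $cvv'\in V$ for $v,v'\in V$. Taking $v'=1$ shows that $c\in L_V$. Hence $vv'\in c^{-1}V=V$, that is, $V\subset L_V$. The reverse inclusion holds since $1\in V$.
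\end{proof}

\subsection{Parallel blocked subspaces}\label{ss:par}

We now set up the induction. Assume Theorem~\ref{t:target} for the proper subsets of~$\cJ$. The subspace $R$ is covered by Lemma~\ref{l:top} or Lemma~\ref{l:split}. So fix $d<\dim R$, and assume that the conclusion of the theorem holds with a constant~$D_0$ for all subspaces which are split or have dimension greater than~$d$.

Let $Q=\Omega\cap\{\Phi_{D_0}\le A_{D_0}\}$, and let $\rho$ and $C(y,z)$ be given by Lemma~\ref{l:branch}. Put
\[ \cZ=\{(y,V)\colon\dim V=d,\ y\in Q_V,\ (y,V)\text{ is blocked}\}. \]
This set is compact by Lemma~\ref{l:open}. Since $Q\cap\Sigma_{D_0}=\emptyset$, no subspace occurring in~$\cZ$ is split.

The orbit $\{u_vy\colon v\in V\}$ of a point $y\in Q_V$ returns to $Q_V$ at every scale. Indeed, for $m\ge1$ write $y=g_{mT}u_{\tilde v}\tilde y$ with $\tilde y\in Q_V$, $\tilde v\in V$ and $|\tilde v|\le3$. By Lemma~\ref{l:branch},
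\begin{equation}\label{eq:return}
u_vy\in Q_V\quad\text{for }v=e^{mT}(z+s^{(m)}-\tilde v),\ z\in V,\ |z|\le\rho,\ s\in C(\tilde y,z).
\end{equation}

\begin{lem}\label{l:drift}
Suppose that $V$ is not split. Let $Y\subset Q_V$ be a nonempty compact set which contains every point of $Q_V$ of the form $u_vy$ with $y\in Y$, $v\in V$. For each $\epsilon\in(0,1/10)$, there are $y'\in Y$ and an affine map $\ell(w)=b+\lambda w$ such that
\begin{enumerate}[\upshape(a)]
\item $\lambda\in L_V$, $|\lambda-1|\le3\epsilon$, $|b|\le\epsilon$, and either $\lambda\ne1$ or $b\notin V$;
\item if $|w|\le1$ and $(u_wy,V)$ is blocked for all $y\in Y$, then $(u_w\ell y',V)$ is blocked.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step~1: two nearby points.} By~\eqref{eq:return}, for any $y\in Y$ there are arbitrarily large $v\in V$ with $u_vy\in Y$. So there is a convergent sequence $y_n\in Y$ with $y_{n+1}=u_{z_n}y_n$ and $|z_n|\ge1$. Write $y_{n+1}=h_ny_n$ with $h_n\to1$, and let $b_n,\lambda_n,c_n$ be the parameters of $h_n$ in~\eqref{eq:cell}.

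We claim that $c_n\ne0$ for large~$n$. Otherwise $h_n^{-1}u_{z_n}$ is an affine map fixing~$y_n$. Each of its components is conjugate to an element of $\PGL_2(\cO_i)$, so its multiplier $\mu$ satisfies $\mu+\mu^{-1}\in\cO_i$. As $\mu$ is close to~$1$, we get $\mu=1$. Since $|z_n|\ge1$, some component of $y_n$ is thus fixed by a nontrivial translation. The fixed point of a parabolic element of $\PGL_2(\cO_i)$ is rational, so this lattice contains a nonzero vector $(v',0)$. Then $\Delta_i(y_n)=0$, although $y_n$ is tame. This proves the claim.

\emph{Step~2: the scale at which they diverge.} Let $\pi\colon R\to V$ be a linear projection and put $\phi_n(v)=h_n(v)-\pi h_n(v)$. Let $r_n$ be the largest number such that
\[ r_n|c_n|\le\epsilon\quad\text{and}\quad|\phi_n(v)|\le\epsilon\ \text{ for all $v\in V$ with $|v|\le r_n$}. \]
Then $r_n\to\infty$. After multiplication by $\prod_i|(1+r_nc_nv)_i|^2$, the maps $v\mapsto\phi_n(r_nv)$ become polynomial maps of bounded degree, bounded on the unit ball of~$V$. Passing to a subsequence, we have $r_nc_n\to c$, and $\phi_n(r_nv)\to\phi(v)$ uniformly on this ball. If $c=0$, then $\phi$ is a polynomial map, and it is nonzero by the maximality of~$r_n$. In any case $h_n(r_nv)/r_n\to u^-_c(v)$, and the bound on $\phi_n$ shows that this limit lies in~$V$. So if $c\ne0$, then $c\in V=L_V$ by Lemma~\ref{l:field}\,\eqref{le:V=L}.

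\emph{Step~3: a return at this scale.} Let $m_n$ be the largest integer with $6e^{m_nT}\le r_n$, and write $y_n=g_{m_nT}u_{\tilde v_n}\tilde y_n$ as in~\eqref{eq:return}. We may assume that $\tilde v_n\to\tilde v$ and $e^{m_nT}/r_n\to\varrho>0$. Choose $z\in V$ with $|z|\le\rho$ such that, if $c=0$, the polynomial $\phi$ does not vanish identically on the line $\varrho(z-\tilde v+\R)$.

By Lemma~\ref{l:branch}\,\eqref{le:sep}, infinitely many numbers $s$ are subsequential limits of points of $C(\tilde y_n,z)$. Choose one such that $v=\varrho(z+s-\tilde v)$ is nonzero and, if $c=0$, satisfies $\phi(v)\ne0$. Along a subsequence, \eqref{eq:return} now gives $v_n\in V$ with
\[ |v_n|\le6e^{m_nT},\qquad v_n/r_n\to v,\qquad Y\ni u_{v_n}y_n\to y'\in Y. \]
Put $\ell_n=u_{\pi h_n(v_n)}h_nu_{-v_n}$. By~\eqref{eq:shift},
\[ \ell_n(w)=\phi_n(v_n)+\frac{\lambda_n}{(1+c_nv_n)^2}\cdot\frac w{1+c_n'w},\qquad |c_n'|\le2\epsilon/r_n. \]
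Hence $\ell_n\to\ell$, where $\ell(w)=\phi(v)+(1+cv)^{-2}w$. If $c=0$, then $\lambda=1$ and $b=\phi(v)$ is a nonzero element of $\ker\pi$. If $c\ne0$, then $cv$ is a small nonzero element of the field~$L_V$, so $\lambda\ne1$. This proves~(a).

For (b), the point
\[ u_w\ell_n(u_{v_n}y_n)=u_{\pi h_n(v_n)}(u_wy_{n+1}) \]
forms a blocked pair with~$V$, and converges to $u_w\ell y'$. By Lemma~\ref{l:open}, it remains to see that it is tame. For $0\le t\le m_nT$, use the left side and the bound $\|g_{-t}u_w\ell_ng_t\|\le100$. For $t\ge m_nT$, use the right side and the bound $e^{-t}|\pi h_n(v_n)+w|\le20$.
\end{proof}

\begin{lem}\label{l:parallel}
Let $(y,V)\in\cZ$ and $z\in R\setminus V$ with $|z|\le\rho/2$. Then $(u_zy,V)$ is not blocked.
\end{lem}
\begin{proof}
Suppose that it is blocked. For $y'\in Q_V$, put
\[ E(y')=\{w\in R\colon|w|\le\rho,\ (u_wy',V)\text{ is blocked}\}. \]
By Lemma~\ref{l:open}, the set $\{(y',w)\colon w\in E(y')\}$ is compact. So for any chain of sets of the form $E(y'')$, the nonempty compact sets $\{y'\colon E(y')\supset E(y'')\}$ have a common point. By Zorn's lemma, there is a maximal set $E$ of this form containing~$E(y)$. In particular, $0,z\in E$. The set
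\[ Y=\{y'\in Q_V\colon E(y')\supset E\}=\{y'\in Q_V\colon E(y')=E\} \]
satisfies the hypothesis of Lemma~\ref{l:drift}.

Let $y'$ and $\ell$ be given by that lemma. Since $u_w\ell=a_\lambda u_{\ell^{-1}(w)}$, Lemma~\ref{l:field}\,\eqref{le:rot} shows that $(u_{\ell^{-1}(w)}y',V)$ is blocked for every $w\in E$. Hence $E=E(y')$ contains all points of $\ell^{-1}(w)+V$ of norm at most~$\rho$. Write
\[ \ell^{-1}(w)\equiv w+\eta_\epsilon(\alpha_\epsilon w+\beta_\epsilon)\pmod V, \]
where $\eta_\epsilon>0$, $\alpha_\epsilon\in L_V$, $\beta_\epsilon$ lies in a fixed complement of~$V$, and $\max(|\alpha_\epsilon|,|\beta_\epsilon|)=1$. Along a sequence $\epsilon\to0$, we have $\eta_\epsilon\to0$ and $(\alpha_\epsilon,\beta_\epsilon)\to(\alpha,\beta)\ne(0,0)$. The iterates of these maps are Euler approximations to the flow of the vector field $\Xi(w)=\alpha w+\beta$. As $E$ is closed, it contains the forward integral curves of $\Xi$ from $0$ and from~$z$, for a short time.

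The vectors $\Xi(0)$ and $\Xi(z)$ cannot both lie in~$V$. Indeed, this would give $\beta=0$, $\alpha\ne0$ and $z\in\alpha^{-1}V=V$. So $E$ contains a smooth curve $w(r)$, defined for $r$ near~$0$, with $\zeta:=w'(0)\notin V$. Put $V'=V+\R\zeta$.

Take any $y'\in Y$ and $s\in C(y',w(0))$, and let $y_m=g_{mT}u_{w(0)+s^{(m)}}y'$. These points are tame and form an $\R$-path in~$Q$. Let $y_\infty\in Q_\R\subset Q_{V'}$ be a limit point. For $v\in V$ and $r\in\R$, the vectors
\[ z_m=v+e^{mT}\bigl(w(e^{-mT}r)-w(0)\bigr) \]
converge to $v+r\zeta$. The pair $(u_{z_m}y_m,V)$ is blocked, because $w(e^{-mT}r)\in E(y')$. By Lemma~\ref{l:open}, $g_tu_{v+r\zeta}y_\infty\notin\cT$ for all~$t$. Thus $(y_\infty,V')$ is blocked. Since $\dim V'>d$ and $y_\infty\notin\Sigma_{D_0}$, this contradicts the induction hypothesis.
\end{proof}

\subsection{Rational relations}

We keep the notation of Section~\ref{ss:par}.

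\begin{lem}\label{l:sheet}
Suppose that $(y,V),(hy,V')\in\cZ$. If $h$ is close enough to~$1$ and $V'$ is close enough to~$V$, uniformly over~$\cZ$, then $h(v)\in V'$ for all $v\in V$ with $|v|\le\rho$.
\end{lem}
\begin{proof}
Otherwise there are pairs $(y_n,V_n),(h_ny_n,V_n')\in\cZ$ with $h_n\to1$ and $V_n,V_n'\to V$, and points $z_n\in V_n$ with $|z_n|\le\rho$ and $h_n(z_n)\notin V_n'$. As $h_n$ is rational, $h_n(z_n+s)\in V_n'$ for only finitely many real~$s$. So we can choose $v_n\in z_n+C(y_n,z_n)$ with $h_n(v_n)\notin V_n'$.

Let $v_n'$ be a point of $V_n'$ nearest to $h_n(v_n)$. Then $0<|v_n'-h_n(v_n)|\to0$. Choose integers $m_n\to\infty$ such that, along a subsequence,
\[ e^{m_nT}\bigl(v_n'-h_n(v_n)\bigr)\to z,\qquad e^{-T}\rho/2\le|z|\le\rho/2. \]
We have $\dist(z,V)=|z|$, so $z\notin V$. By Lemma~\ref{l:branch}, $g_{m_nT}u_{v_n}y_n=u_{r_n}y_n'$ with $r_n\in[0,2]$ and $(y_n',V_n)\in\cZ$. We may assume that $r_n\to r$ and $y_n'\to y'$. Then $(y',V)\in\cZ$.

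For $0\le t\le m_nT$, write
\[ g_tu_{v_n'}h_ny_n=\ell_{n,t}\,g_tu_{v_n}y_n,\qquad \ell_{n,t}(w)=e^t\bigl(h_n(v_n+e^{-t}w)-v_n'\bigr). \]
By~\eqref{eq:shift}, $\|\ell_{n,t}\|\le4$ for large~$n$, and $\ell_{n,m_nT}\to u_z$. The first fact, together with $h_ny_n\in Q_{V_n'}$ and $|v_n'|\le4$, shows that $g_{m_nT}u_{v_n'}h_ny_n$ is tame. This point forms a blocked pair with~$V_n'$ and converges to $u_{z+r}y'$. So $(u_zy',V)$ is blocked, contrary to Lemma~\ref{l:parallel}.
\end{proof}

\begin{lem}\label{l:rational}
There is $D\ge D_0$ such that $y\in\Sigma_D$ for all $(y,V)\in\cZ$.
\end{lem}
\begin{proof}
Fix $(y,V)\in\cZ$ and write $y=g\Gamma$. Say that $h\in G$ \emph{preserves}~$V$ if it maps some nonempty open subset of $V$ into~$V$. Being rational, it then maps into $V$ every point of $V$ at which it is finite. These points are dense in~$V$, and $h$ is a local diffeomorphism of $V$ at each of them. So such elements form a group. Let $H$ be its intersection with the stabilizer $g\Gamma g^{-1}$ of~$y$. Each projection $H_i$ is discrete. We use standard facts on such groups from~\cite[Chapter~5]{Be}.

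\emph{Step~1: $H$ is large.} Let $z\in V$, $|z|\le\rho$ and $s\in C(y,z)$. Put $v_m=z+s^{(m)}$ and $y_m=g_{mT}u_{v_m}y$. Then $(y_m,V)\in\cZ$. By compactness, there are arbitrarily large $n>m$ with $y_n=hy_m$ and $h$ arbitrarily close to~$1$. By Lemma~\ref{l:sheet},
\[ u_{-v_n}g_{-nT}\,h\,g_{mT}u_{v_m}\in H. \]
In each coordinate, this element maps the disc of radius $3e^{-mT}$ about~$v_m$ into the disc of radius $4e^{-nT}$ about~$v_n$, which lies strictly inside the first one. So it has an attracting fixed point there. Hence the limit set of $H_i$ contains $z_i+C(y,z)$, and $H_i$ is non-elementary.

In particular, some $h\in H$ has a component which moves~$\infty$. Choose a real $s$ at which $h$ is finite and write $h(s+w)=b+\lambda u^-_c(w)$. Then $c\ne0$, $b\in V$ and $\lambda V=V$. So $u_c^-$ preserves~$V$, and $V=L_V$ by Lemma~\ref{l:field}\,\eqref{le:V=L}.

\emph{Step~2: the relation.} Since $V\ne R$, Lemma~\ref{l:field}\,\eqref{le:field} gives $i,j,\sigma$ with $R_i=R_j$ and $v_i=\sigma(v_j)$ for all $v\in V$, as follows.
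\begin{enumerate}[(i)]
\item If $V=\R$ and some $R_i=\C$, take $j=i$ and let $\sigma$ be complex conjugation.
\item If $V=\R$ and all the fields are~$\Q$, take $i\ne j$ and let $\sigma$ be the identity.
\item If $V\cong\C$, take any $i\ne j$ and the corresponding~$\sigma$.
\end{enumerate}
If $h\in G$ maps a real interval into~$V$, then $h_i=\sigma(h_j)$, because these two M\"obius maps agree on that interval. Put $M=g_i^{-1}\sigma(g_j)$. We obtain
\begin{equation}\label{eq:inter}
\gamma_iM=M\sigma(\gamma_j)\quad\text{for all }\gamma\in g^{-1}Hg,
\end{equation}
up to scalars. For $\gamma$ in the commutator subgroup the scalars cancel, so \eqref{eq:inter} holds exactly, with matrices $\gamma_i\in\SL_2(\cO_i)$ and $\gamma_j\in\SL_2(\cO_j)$. The group $[H_i,H_i]$ is an infinite normal subgroup of~$H_i$. It therefore has the same limit set and is non-elementary.

Suppose that $K_i\ne K_j$, which is possible only in case~(iii). The traces of these matrices $\gamma_i$ then lie in $K_i\cap K_j=\Q$. A non-elementary group with real traces preserves a circle or line, which contains its limit set. But $z_i$ now ranges over a disc. So by Step~1, the limit set has infinitely many points on each of infinitely many horizontal lines. This contradiction shows that $K_i=K_j$.

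The matrices $\gamma_i$ have no common eigenvector. By Schur's lemma, the linear system~\eqref{eq:inter} determines $M$ up to a scalar. Its coefficients lie in~$K_i$, so $M$ is proportional to a matrix $M_0$ over~$\cO_i$. Then $B=\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)M_0$ is a rational relation, and $B^g$ is antisymmetric. Thus $P_{B,g}=0$.

\emph{Step~3: uniformity.} Let $(hy,V')\in\cZ$ be close to $(y,V)$, with $h$ close to~$1$. By Lemma~\ref{l:sheet}, $h^{-1}$ maps a real interval into~$V$. So $h_i=\sigma(h_j)$, and replacing $g$ by $hg$ does not change~$M$, up to a scalar. Hence $P_{B,hg}=0$. Since $\cZ$ is compact, one value of $D$ serves for all its points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:target}]
It remains to complete the induction step. Let $D$ be given by Lemma~\ref{l:rational}. Suppose that $\dim V=d$, $y\in\Omega_V\setminus\Sigma_D$ and $(y,V)$ is blocked. Construct an $\R$-path from~$y$ which satisfies, at each step, the inequalities of Lemma~\ref{l:contr} for $F$, $\Phi_{D_0}$ and~$\Phi_D$. It stays in~$\Omega$, and eventually $\Phi_{D_0}\le A_{D_0}$ and $\Phi_D\le A_D$ along it. So a limit point $y'$ lies in $Q_V\setminus\Sigma_D$. By Lemma~\ref{l:open}, $(y',V)$ is blocked. This contradicts Lemma~\ref{l:rational}.
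\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{sc:main}

In this section, we fix independent maps~$f_i$ and a compact interval $I$ in their domain. With $\kappa_i$ as in Theorem~\ref{t:target}, set
\begin{equation}\label{eq:eps}
\epsilon_i=\Bigl(\frac{\kappa_i}{100\cdot4^ie^TA^2}\Bigr)^2.
\end{equation}

\subsection{Sketch of the proof}

We construct $x$ by nested intervals. Each stage involves finitely many of the maps. It creates an approximation of almost exactly the required quality in one factor, and keeps the others away from the cusps. Under magnification the curve $(f_i(x))_i$ looks like the diagonal~$\R$, and independence allows us to move away from~$\Sigma_D$. Theorem~\ref{t:target} then takes us to a target, which we obtain from Hall's theorem. A further height function allows the construction to avoid any given set of $\mathcal H^{1-\theta}$-measure zero, and this gives the dimension bound.

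\subsection{Exact approximation}

\begin{lem}\label{l:hall}
Let $J\subset(0,1/256)$ be a nonempty open interval and $\iota\in\cI$. There is a target $(U,S)$ in the factor~$\iota$ such that, for all $y\in U$ and all $z\in R_\iota$ with $|z|\le3$,
\begin{equation}\label{eq:U}
\delta(g_Sy)>1/5\quad\text{and}\quad\min_{0\le r\le S}\delta(g_ru_{e^{-S}z}y)^2\in J.
\end{equation}
\end{lem}
\begin{proof}
Pick $\tau\in J$. Hall~\cite{Ha} proved that every real number is the sum of an integer and two irrational numbers in $(0,1)$ with partial quotients at most~$4$. So $1/\tau=\alpha-\beta$, where $\alpha$ and $\beta$ are real and
\[ |q|^2|\alpha-p/q|\ge1/6,\qquad|q|^2|\beta-p/q|\ge1/6 \]
for all $p,q\in\Z$, $q\ne0$. These inequalities persist for $p,q\in\cO_\iota$. Indeed, if $p/q$ is real, then $q$ is a multiple of its reduced denominator. Otherwise $|\operatorname{Im}(p\bar q)|\ge\sqrt3/2$.

Let $y^0\in X_\iota$ be the lattice of vectors $\sqrt\tau\,(p-q\alpha,p-q\beta)$. If $q\ne0$, then $p/q$ is at distance at least $1/(2\tau)$ from one of $\alpha,\beta$. The product of the two coordinates therefore has modulus at least~$1/12$. Taking into account the vectors with $q=0$, we get
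\[ \delta(y^0)^2=\tau,\qquad\delta(g_ry^0)^2\ge\min(\tau e^{|r|},1/12)\quad\text{for all }r\in\R. \]

Put $r_0=\log(1/\tau)$ and $y^*=g_{-r_0}y^0$. Then $\Delta(y^*)>1/4$, and $\delta(g_ry^*)>1/4$ for $r\ge2r_0$. By~\eqref{eq:lip}, $\delta(g_ru_{e^{-S}z}y^*)>1/16$ for $2r_0\le r\le S$. On $[0,2r_0]$, this quantity converges uniformly to $\delta(g_ry^*)$ as $S\to\infty$. So $y^*$ satisfies~\eqref{eq:U} for large~$S$. Let $U$ be the set of all $y$ which satisfy~\eqref{eq:U} for every $|z|\le3$. It is open and invariant under the $a_\lambda$ with $|\lambda|=1$.
\end{proof}

\subsection{An auxiliary family of intervals}

For a finite set~$\cJ$, write $f=(f_i)_{i\in\cJ}$ and
\[ \mathbf g(x,t)=g_t\,a_{f'(x)}^{-1}\,u_{f(x)},\qquad y(x,t)=\mathbf g(x,t)\Gamma,\qquad\delta_i(x,t)=\delta_i(y(x,t)). \]
We have
\[ \mathbf g(x',t)\mathbf g(x,t)^{-1}(w)=\frac{f'(x)w-e^t(f(x')-f(x))}{f'(x')}. \]
Since $f'$ is uniformly continuous on~$I$, it follows that
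\begin{equation}\label{eq:lin}
\mathbf g(x+se^{-t},t+r)=h\,g_ru_s\,\mathbf g(x,t),\qquad h\to1\text{ as }t\to\infty,
\end{equation}
uniformly for points in~$I$ and bounded $s,r$. Choose $t_k^*$ such that, for $t\ge t_k^*$, $|s|\le3$ and $0\le r\le T$, the factor $h$ changes each $\delta_i$ with $i\le k$ by a factor of at most~$2$. Here and below, $i\le k$ is understood to include $i\in\cI$.

Let $\omega$ be a finite Borel measure on~$\R$, to be chosen later, and put
\[ \Psi(x,t)=e^{(1-\theta)t}\int\bigl(1+e^t|x-x'|\bigr)^{-2}\,d\omega(x'). \]
Directly from the definition,
\begin{equation}\label{eq:Psilip}
\Psi(x+se^{-t},t+r)\le(1+|s|)^2e^{2|r|}\Psi(x,t).
\end{equation}
Moreover, $\int_0^1e^T(1+e^T|s-\xi|)^{-2}\,ds\le18(1+|\xi|)^{-2}$ for all $\xi\in\R$. Since $e^{\theta T}\ge1800$, Markov's inequality gives
\begin{equation}\label{eq:Psi}
\Psi(x+se^{-t},t+T)\le\Psi(x,t)/10
\end{equation}
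for all $s\in[0,1]$ outside a set of measure at most~$1/10$.

For $k\ge0$, call $(x,t)$ \emph{$k$-good} if $[x-5e^{-t},x+5e^{-t}]\subset I$, $t\ge t_k^*$, $\Psi(x,t)\le1$, and $\delta_i(x,t)\ge\kappa_i$ for all $i\le k$.

\begin{lem}\label{l:stage}
Let $(x,t)$ be $k$-good, let $\iota\le k+1$, and let $J\subset(0,\epsilon_\iota)$ be a nonempty open interval. There are $S>0$ and $(k+1)$-good pairs $(x',t')$, with $t'$ arbitrarily large and $|x'-x|\le2e^{-t}$, such that the following statements hold whenever $|x''-x'|\le3e^{-t'}$.
\begin{enumerate}[\upshape(a)]
\item \label{le:in} $\min\{\delta_\iota(x'',r)^2\colon t'-S\le r\le t'\}\in J$.
\item \label{le:out} $\delta_i(x'',r)^2>\epsilon_i$ for $i\le k$ and $t\le r\le t'$, except possibly when $i=\iota$ and $r\ge t'-S$.
\item \label{le:Psi} $\Psi(x'',r)\le16e^{2T}$ for $t\le r\le t'$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cJ=\{i\colon i\le k+1\}$. Take the target from Lemma~\ref{l:hall} and the constant $D$ from Theorem~\ref{t:target}.

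\emph{Step~1: leaving $\Sigma_D$.} Put $x_0=x$, $t_m=t+mT$ and $x_{m+1}=x_m+s_me^{-t_m}$. We impose at most four conditions on $s_m\in[0,1]$, each excluding a set of measure at most~$1/10$. So there are always two choices at least $1/2$ apart.

First, we impose~\eqref{eq:Psi}, so that $\Psi(x_m,t_m)\le10^{-m}$.

Second, we impose Lemma~\ref{l:contr}\,\eqref{le:F} at $y(x_m,t_m)$, with the weights $w_i=2^{-i}\kappa_i^{1/2}$ for $i\le k$ and $w_{k+1}=0$. Initially $F_{\bm w}\le1\le A$. Allowing for the error in~\eqref{eq:lin}, each step replaces $F_{\bm w}$ by at most $(F_{\bm w}+A)/5$. Hence $F_{\bm w}\le A$ throughout, and
\begin{equation}\label{eq:keep}
\delta_i(x_m,t_m)\ge4^{-i}\kappa_iA^{-2}\quad\text{for }i\le k,\ m\ge0.
\end{equation}

Third, once $t_m\ge t^*_{k+1}$, we impose Lemma~\ref{l:contr}\,\eqref{le:F} for~$F$. Then $y(x_m,t_m)\in\Omega$ for all large~$m$.

Finally, fix a large $m_0$, and let $\cB$ be the set of $B\in\cB_D$ with $\|P_{B,\mathbf g(x_{m_0},t_{m_0})}\|\ge1$. Only finitely many relations are omitted, and $\Phi_\cB(\mathbf g(x_{m_0},t_{m_0}))=0$. For $m\ge m_0$, we impose Lemma~\ref{l:contr}\,\eqref{le:Phi} for~$\cB$. By~\eqref{eq:finite}, there is a neighbourhood of~$1$, independent of~$\cB$, such that for $h$ in it the conditions $g\Gamma\in\Omega$ and $\Phi_\cB(g)\le A_D/5$ imply $\Phi_\cB(hg)\le A_D$. So if $m_0$ is large enough, then \eqref{eq:lin} gives $\Phi_\cB(\mathbf g(x_m,t_m))\le A_D$ for all $m\ge m_0$.

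The choices made after step~$m_0$ give uncountably many limits $x_\infty=\lim x_m$. By independence, we can arrange that $f(x_\infty)$ satisfies none of the omitted relations. For each omitted~$B$,
\[ |P_{B,\mathbf g(x_m,t_m)}(0)|=\frac{e^{t_m}}{|f_i'(x_m)f_j'(x_m)|^{1/2}}\,\biggl|(f_i(x_m),1)\,B\begin{pmatrix}\sigma(f_j(x_m))\\1\end{pmatrix}\biggr|\to\infty. \]
Thus $\Phi_D(y(x_m,t_m))\le A_D$ for large~$m$. Let $y(x_m,t_m)\to y$ along a subsequence. Then $y\notin\Sigma_D$. By~\eqref{eq:lin} and a diagonal argument, $y\in\Omega_\R$.

\emph{Step~2: reaching the target.} Theorem~\ref{t:target} gives $r_0,s\in\R$ with $y':=g_{r_0}u_sy\in\cT$. For large $m$ in the subsequence, put
\[ x'=x_m+se^{-t_m},\qquad t'=t_m+r_0. \]
Then $|x'-x|\le2e^{-t}$. As $m\to\infty$, we have $y(x',t')\to y'$ and $\Psi(x',t')\to0$. By the definition of~$\cT$ and~\eqref{eq:U}, $\delta_i(y')>\kappa_i$ for all $i\in\cJ$. So $(x',t')$ is $(k+1)$-good.

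Fix $r_1\ge\max(0,S-r_0)$ with $e^{r_1}\ge|s|+3e^{-r_0}$, and write $x''=x'+s''e^{-t'}$ with $|s''|\le3$. We distinguish two ranges of~$r$.

\paragraph{Case~1: $t\le r\le t_m-r_1$} Let $t_l\le r<t_{l+1}$. Then $|x''-x_l|\le3e^{-t_l}$. By \eqref{eq:lip}, \eqref{eq:lin} and~\eqref{eq:keep},
\[ \delta_i(x'',r)\ge e^{-T/2}4^{-i}\kappa_iA^{-2}/8>\sqrt{\epsilon_i}\quad\text{for }i\le k. \]
By~\eqref{eq:Psilip}, $\Psi(x'',r)\le16e^{2T}$.

\paragraph{Case~2: $t_m-r_1\le r\le t'$} This range has bounded length and contains $[t'-S,t']$. By~\eqref{eq:Psilip}, $\Psi(x'',r)\to0$ uniformly as $m\to\infty$. By~\eqref{eq:lin}, the distance from $y(x'',r)$ to $g_{r-t'}u_{s''}y'$ also tends to~$0$ uniformly. Since $g_{-S}y'_\iota\in U$, statement~\eqref{le:in} follows from~\eqref{eq:U}. For the pairs $(i,r)$ in~\eqref{le:out}, the definition of~$\cT$ and~\eqref{eq:lip} give $\delta_i(g_{r-t'}u_{s''}y')\ge\kappa_i/4>\sqrt{\epsilon_i}$.
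\end{proof}

\subsection{Lower bound for Hausdorff dimension}

Let $Z$ be the set in Theorem~\ref{t:main}.

\begin{lem}\label{l:point}
For every finite Borel measure~$\omega$, there is $x\in Z$ with $\sup_{t\ge0}\Psi(x,t)<\infty$.
\end{lem}
\begin{proof}
Since $\int_\R\Psi(x,t)\,dx=2e^{-\theta t}\omega(\R)\to0$, there is a $0$-good pair $(x_0,t_0)$. Choose indices $\iota_n\le n$ such that each element of $\cI$ occurs infinitely often. For $n\ge1$, apply Lemma~\ref{l:stage} to $(x_{n-1},t_{n-1})$ with $k=n-1$, $\iota=\iota_n$ and
\[ J_n=\bigl((1-2^{-n})\tau_\iota,(1-2^{-n-1})\tau_\iota\bigr). \]
This gives $S_n$ and an $n$-good pair $(x_n,t_n)$. We take $t_n$ so large that $t_n-S_n\ge t_{n-1}+2$ and
\begin{equation}\label{eq:late}
r^2\psi_\iota(r)>\sup J_n\quad\text{whenever }r^2\ge\frac{\tau_\iota e^{t_n-S_n}}{6\max_I|f_\iota'|},\ r>0.
\end{equation}
The intervals $[x_n-3e^{-t_n},x_n+3e^{-t_n}]$ are nested. Let $x$ be their common point. By Lemma~\ref{l:stage}\,\eqref{le:Psi}, $\Psi(x,\cdot)$ is bounded.

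Fix $i$, and write $z=f_i(x)$ and $b=|f_i'(x)|$. By Lemma~\ref{l:stage}\,\eqref{le:in} and~\eqref{le:out},
\begin{equation}\label{eq:liminf}
\liminf_{t\to\infty}\delta_i(x,t)^2=\tau_i.
\end{equation}
The coordinates of the lattice vector corresponding to $(p,q)\in\cO_i^2$ have squared moduli
\[ e^tb^{-1}|qz-p|^2\quad\text{and}\quad e^{-t}b|q|^2. \]
In particular, \eqref{eq:liminf} shows that $z\notin K_i$. Suppose that $|q||qz-p|\le\tau'<\tau_i$ for infinitely many pairs with $q\ne0$. The times at which the two squared moduli agree then tend to infinity, and $\delta_i(x,t)^2\le\tau'$ at these times. This contradicts~\eqref{eq:liminf}. Since $r^2\psi_i(r)\to\tau_i$, we conclude that $z\notin W_{K_i}(c\psi_i)$ for every $c<1$.

Now let $n$ be large with $\iota_n=i$. At some time $t\in[t_n-S_n,t_n]$, there is a nonzero $(p,q)$ for which both squared moduli are less than $\sup J_n$. So $|q||qz-p|<\sup J_n$. At time $t-1$, the first squared modulus is less than~$\tau_i/2$. By~\eqref{eq:liminf}, the second then exceeds~$\tau_i/2$, which gives $|q|^2\ge\tau_ie^t/(6b)$. By~\eqref{eq:late}, $|z-p/q|<\psi_i(|q|)$. These denominators are unbounded, so $z\in W_{K_i}(\psi_i)$. Thus $x\in Z$.
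\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We show that $\mathcal H^{1-\theta}(Z)>0$. Suppose not. For each $n\ge1$, cover $Z$ by intervals with centres $x_{n,l}$ and radii $r_{n,l}>0$ such that $\sum_lr_{n,l}^{1-\theta}\le4^{-n}$. Let $\omega$ be the sum of the point masses of weight $2^nr_{n,l}^{1-\theta}$ at the points~$x_{n,l}$. This measure is finite. Every $x\in Z$ lies, for each~$n$, in one of the intervals of the $n$th cover, and then
\[ \Psi(x,-\log r_{n,l})\ge2^n/4. \]
So $\Psi(x,\cdot)$ is unbounded for every $x\in Z$, contrary to Lemma~\ref{l:point}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:curve} and~\ref{t:many}]
Theorem~\ref{t:curve} is Theorem~\ref{t:main} for a parametrization of the arc. An analytic arc which is not contained in a given circle meets it in an at most countable set.

For Theorem~\ref{t:many}\,(a), take $K_i=\Q$ and $f_i(x)=x^i$ on $(1,2)$. For $i\ne j$, the left side of~\eqref{eq:rel} is a nontrivial linear combination of $x^{i+j}$, $x^i$, $x^j$ and~$1$. So the maps are independent.

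For (b), let $K_1,K_2,\dotsc$ be the list of all imaginary quadratic fields, and take $f_i(x)=x+\sqrt{-1}\,y$ for every~$i$. Only countably many horizontal lines are rational for one of these fields. So the maps are independent for all but countably many $y\in\R$. By the preceding proof, the set in~(b) has positive $\mathcal H^{1-\theta}$-measure on almost every horizontal line. A plane set of $\mathcal H^{2-\theta}$-measure zero meets almost every horizontal line in a set of $\mathcal H^{1-\theta}$-measure zero~\cite[Theorem~7.7]{Mat}. Hence our set has dimension at least $2-\theta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BdS} P.~Bandi and N.~de Saxc\'e, \emph{Hausdorff dimension and exact approximation order in $\R^n$}, preprint (2023).

\bibitem{Be} A.~F.~Beardon, \emph{The geometry of discrete groups}, Springer, 1983.

\bibitem{BDV} V.~Beresnevich, D.~Dickinson and S.~Velani, \emph{Sets of exact `logarithmic' order in the theory of Diophantine approximation}, Math. Ann. \textbf{321} (2001).

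\bibitem{BG} W.~Bosma and D.~Gruenewald, \emph{Complex numbers with bounded partial quotients}, J. Aust. Math. Soc. \textbf{93} (2012).

\bibitem{Bu1} Y.~Bugeaud, \emph{Sets of exact approximation order by rational numbers}, Math. Ann. \textbf{327} (2003).

\bibitem{Bu2} Y.~Bugeaud, \emph{Sets of exact approximation order by rational numbers II}, Unif. Distrib. Theory \textbf{3} (2008).

\bibitem{BM} Y.~Bugeaud and C.~G.~Moreira, \emph{Sets of exact approximation order by rational numbers III}, Acta Arith. \textbf{146} (2011).

\bibitem{CWZ} Y.~Cheung, Z.~W.~Wang and R.~Zhang, \emph{Existence of a Hall ray in two-dimensional Lagrange spectra}, arXiv:2609.23464.

\bibitem{DM} S.~G.~Dani and G.~A.~Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16} (1993).

\bibitem{Da} H.~Davenport, \emph{A note on Diophantine approximation II}, Mathematika \textbf{11} (1964).

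\bibitem{EGL} M.~Einsiedler, A.~Ghosh and B.~Lytle, \emph{Badly approximable vectors, $C^1$ curves and number fields}, Ergodic Theory Dynam. Systems \textbf{36} (2016).

\bibitem{EMM} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998).

\bibitem{Ha} M.~Hall, \emph{On the sum and product of continued fractions}, Ann. of Math. \textbf{48} (1947).

\bibitem{HLW} Y.~He, B.~Li and B.~Wang, \emph{Hausdorff dimension for exactly approximable matrices}, arXiv:2610.03442.

\bibitem{HX} Y.~He and Y.~Xiong, \emph{Sets of exact approximation order by complex rational numbers}, Math. Z. \textbf{301} (2022).

\bibitem{Hi} R.~Hines, \emph{Badly approximable numbers over imaginary quadratic fields}, Acta Arith. \textbf{190} (2019).

\bibitem{Kl} D.~Kleinbock, \emph{Density of the multidimensional Lagrange spectrum}, arXiv:2608.30735.

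\bibitem{LO} M.~Lee and H.~Oh, \emph{Orbit closures of unipotent flows for hyperbolic manifolds with Fuchsian ends}, arXiv:1902.06621.

\bibitem{LMY} E.~Lindenstrauss, A.~Mohammadi and L.~Yang, \emph{Polynomially effective equidistribution for unipotent orbits in products of $\SL_2$ factors}, arXiv:2601.09983.

\bibitem{Ma} G.~A.~Margulis, \emph{Discrete subgroups and ergodic theory}, in: Number theory, trace formulas and discrete groups, Academic Press, 1989.

\bibitem{Mat} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Mc} C.~T.~McMullen, \emph{Winning sets, quasiconformal maps and Diophantine approximation}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem{MMO} C.~T.~McMullen, A.~Mohammadi and H.~Oh, \emph{Geodesic planes in hyperbolic $3$-manifolds}, Invent. Math. \textbf{209} (2017).

\bibitem{MO} A.~Mohammadi and H.~Oh, \emph{Isolations of geodesic planes in the frame bundle of a hyperbolic $3$-manifold}, Compos. Math. \textbf{159} (2023).

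\bibitem{Mo} C.~G.~Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. \textbf{188} (2018).

\bibitem{PP} J.~Parkkonen and F.~Paulin, \emph{Prescribing the behaviour of geodesics in negative curvature}, Geom. Topol. \textbf{14} (2010).

\bibitem{Sc} W.~M.~Schmidt, \emph{On badly approximable numbers and certain games}, Trans. Amer. Math. Soc. \textbf{123} (1966).

\bibitem{Sh} N.~A.~Shah, \emph{Limiting distributions of curves under geodesic flow on hyperbolic manifolds}, Duke Math. J. \textbf{148} (2009).

\bibitem{Ts} J.~Tseng, \emph{An arithmetic theory of simultaneous rational-translation Lagrange equality spectra}, arXiv:2611.27825.

\end{thebibliography}

\end{document}
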